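\documentclass[11pt, reqno]{amsart}
\usepackage{amsfonts,amssymb,mathrsfs}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\PF}{\mathcal{P}}
\newcommand{\UE}{\mathcal{E}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Stab}{Stab}

\begin{document}

\title{Proper holomorphic maps of Teichm\"uller spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every proper holomorphic self-map of a Teichm\"uller space of finite dimension at least two is an automorphism. This is the analogue of Alexander's theorem for the ball, and it extends Royden's theorem from biholomorphisms to proper maps. More generally, every irreducible proper holomorphic correspondence between two such spaces is the graph of a biholomorphism. We use horofunctions to isolate one branch of the correspondence in a cone, and then rescale to show that this branch approaches a biholomorphism at infinity. As applications, we prove that the normal proper images of a Teichm\"uller space are its quotients by finite groups of automorphisms, and that no proper correspondence joins it to a bounded convex domain.
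\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
The rigidity of \textit{proper holomorphic maps} is one of the basic differences between function theory in one and in several variables. The disc has proper self-maps of every degree, the finite Blaschke products. In 1977 Alexander \cite{Al} showed that for $N\geq 2$ the only proper holomorphic self-maps of the ball of $\C^N$ are its automorphisms. The same is true for irreducible bounded symmetric domains of higher rank \cite{HN}. Rudin \cite{Ru} proved that every proper holomorphic map from the ball onto a domain of $\C^N$ is a quotient by a finite group. The natural setting for such results is that of proper holomorphic correspondences, that is, of multivalued proper maps (see e.g.\ \cite{BB}).

Let $\T=\T_{g,n}$ be the Teichm\"uller space of a surface of genus $g$ with $n$ punctures. The Bers embedding realizes $\T$ as a bounded domain of $\C^N$, where $N=3g-3+n$, and for $N=1$ it is biholomorphic to the disc. For $N\geq2$ its automorphisms were determined by Royden \cite{Ro} and Earle--Kra \cite{EK}: they are induced by mapping classes, provided that $\T_{1,2}$ is regarded as $\T_{0,5}$. This rigidity has since been extended to holomorphic maps between moduli spaces \cite{AAS}, to quasi-isometries \cite{Bo,EMR}, and to holomorphic isometric embeddings \cite{BS}. These results assume that the map is equivariant or coarsely preserves distances, so they do not exclude analogues of Blaschke products.

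As far as we know, the question whether Alexander's theorem holds for $\T$ has not been answered for any surface with $N\geq 2$. The classical proofs use the regularity of the boundary or the homogeneity of the domain, and neither is available here. We answer the question for all surfaces.

\begin{theorem}\label{intro1}
Every proper holomorphic map between two Teichm\"uller spaces of the same finite dimension $N\geq2$ is a biholomorphism. In particular, if $3g-3+n\geq 2$ and $(g,n)\neq(1,2)$, then every proper holomorphic self-map of $\T_{g,n}$ is induced by a mapping class.
\end{theorem}

Theorem \ref{intro1} follows by applying our main result to the graph of the map. Correspondences are defined in Section \ref{sec:corr}.

\begin{theorem}\label{intro2}
Let $\T,\T'$ be Teichm\"uller spaces of finite dimension $N\geq2$. Every irreducible proper holomorphic correspondence $V\subseteq\T\times\T'$ is the graph of a biholomorphism.
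\end{theorem}

One step of our method parallels the work of Arosio, Fiacchi, Gontard and Guerini \cite{AFGG} on the horofunction and Gromov compactifications. They show that two rays at bounded distance in a strongly pseudoconvex domain approach each other, by rescaling along one ray and applying a uniqueness theorem in the limit. Their theorems do not apply to $\T$, which is not Gromov hyperbolic, but a similar argument works. In place of the two rays we have a branch of $V$ and a biholomorphism. The limit domain is $\T$ itself, and the uniqueness theorem is the discreteness of $\Aut(\T)$.

In Section \ref{sec:horo} we compare the horofunctions given by extremal length with the Gromov boundary of the curve graph. We deduce that an orbit of the mapping class group is coarsely locally connected near a uniquely ergodic foliation. In Section \ref{sec:corr} we prove a Schwarz lemma which matches two fibers of $V$ point by point, with an additive error depending only on the degree.

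In Section \ref{sec:rescaling} we find points in the thick part of $\T$ at which one branch of $V$ is far from all the others. By rescaling, such a branch is close to a biholomorphism on a large ball. In Section \ref{sec:approach} horofunctions show that the branch remains isolated in a whole cone. Discreteness and local connectedness then force the approximating biholomorphism to stay the same as we move to infinity. A second rescaling shows that the distance between the two maps tends to zero along sequences in many rays, and the theorem of F.\ and M.\ Riesz shows that the maps coincide.

Rescaling was introduced in the study of proper maps by Pinchuk \cite{Pi}. The use of boundary values in the Bers embedding to identify two holomorphic maps goes back to Imayoshi and Shiga \cite{IS}, and propagating a local approximation by a mapping class is a familiar step in quasi-isometric rigidity \cite{EMR}.

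We also obtain results in which only one of the two spaces is a Teichm\"uller space.

\begin{theorem}\label{intro3}
Let $\T=\T_{g,n}$ have dimension $N\geq2$.
\begin{enumerate}
\item Every proper holomorphic map from $\T$ to a connected normal complex space of dimension $N$ is, up to a biholomorphism of the target, the quotient map by a finite subgroup of $\Aut(\T)$.
\item If $g\geq4$ and $n=0$, every proper holomorphic map from $\T$ to a connected complex manifold of dimension $N$ is a biholomorphism.
\item There is no proper holomorphic correspondence between $\T$ and a bounded convex domain of $\C^N$. In particular there is no proper holomorphic map in either direction.
\end{enumerate}
\end{theorem}

Points (1) and (2) are proved in Section \ref{sec:images}. Point (3) is Theorem \ref{convex}. It extends Markovic's theorem that $\T$ is not biholomorphic to a convex domain \cite{Mar,GM}, and it relies on his result on the Carath\'eodory distance.

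\section{Background}\label{sec:background}

We write $d_D$ for the Kobayashi distance of a bounded domain $D\subseteq\C^N$, normalized so that $\tanh d_\D(0,r)=r$. We omit the subscript when no confusion can arise, and $B(x,R)$ denotes the open Kobayashi ball. A \textit{complex geodesic} is a holomorphic isometric embedding $\D\to D$.

\begin{definition}\label{admissible}
A bounded domain $D\subseteq\C^N$ is \textit{admissible} if
\begin{enumerate}
\item closed Kobayashi balls are compact,
\item any two points lie on a complex geodesic,
\item the function $\log\tanh d_D(\cdot,w)$ is plurisubharmonic for every $w\in D$.
\end{enumerate}
\end{definition}

Bounded convex domains are admissible, and their Kobayashi and Carath\'eodory distances agree, by Lempert's theorem \cite{Le,JP}.

Let $S$ be an oriented surface of genus $g$ with $n$ punctures, with $N=3g-3+n\geq2$. We identify its Teichm\"uller space $\T$ with a bounded domain of $\C^N$ by a Bers embedding, and we fix a base point $o\in\T$. The mapping class group $\Mod(S)$ acts properly discontinuously on $\T$ by biholomorphisms. We refer to \cite{FM} for standard facts about this group.

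\begin{theorem}[Royden \cite{Ro}, Earle--Kra \cite{EK}]\label{royden}
The Kobayashi distance of $\T$ is the Teichm\"uller distance, and Teichm\"uller discs are complex geodesics. If $(g,n)\neq(1,2)$, every automorphism of $\T$ is induced by an element of $\Mod(S)$.
\end{theorem}

Since $\T_{1,2}$ is biholomorphic to $\T_{0,5}$, we may and do assume that $(g,n)\neq(1,2)$. We set
$$\Gamma:=\Aut(\T),\qquad K:=\Gamma\cdot B(o,1).$$

\begin{remark}\label{discrete}
The group $\Gamma$ is countable, and there is $0<\eta\leq 1/2$ with the following property: if $y\in\Gamma o$ and $\Phi\in\Gamma$ moves every point of $B(y,1)$ by less than $2\eta$, then $\Phi={\rm id}$. Indeed, by conjugation we may assume that $y=o$. Only finitely many elements of $\Gamma$ move $o$ by less than $1$, and each nontrivial one moves some point of $B(o,1)$.
\end{remark}

\begin{theorem}[Krushkal \cite{Kr}; see Miyachi \cite{Miy} for another proof]\label{green}
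The pluricomplex Green function of $\T$ with pole $w$ is $\log\tanh d(\cdot,w)$. In particular this function is plurisubharmonic, and $\T$ is admissible.
\end{theorem}

We now recall some properties of extremal length \cite{HM,Ke}. We identify the sphere of projective measured foliations with the set $\PF$ of measured foliations $F$ such that $\Ext_o(F)=1$. For $F\in\PF$ set
$$h_F(x):=\tfrac12\log\Ext_x(F),\qquad x\in\T.$$
This function is $1$-Lipschitz and vanishes at $o$. The intersection number $i(\cdot,\cdot)$ is continuous on $\PF\times\PF$, and Minsky's inequality \cite{Min} reads
\begin{equation}\label{minsky}
\log i(F,G)\leq h_F(x)+h_G(x),\qquad F,G\in\PF,\ x\in\T.
\end{equation}

A quadratic differential $q$ of norm one at $x\in\T$ defines a geodesic ray $r$ starting at $x$. The class $F\in\PF$ of its vertical foliation depends continuously on $q$ and satisfies
\begin{equation}\label{ray}
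h_F(r(t))=h_F(x)-t,\qquad t\geq0.
\end{equation}
We call $F$ the \textit{foliation of the ray}. For all $x\in\T$ and $F\in\PF$ there is exactly one ray starting at $x$ with foliation $F$. When $x=o$ we denote it by $r_F$.

\begin{definition}[Visual compactification]
The map $(F,t)\mapsto r_F(t)$ is a homeomorphism from $\PF\times(0,+\infty)$ to $\T\setminus\{o\}$. Adding the points with $t=+\infty$ we obtain a metrizable compactification $\overline\T=\T\sqcup\PF$. The \textit{cone} over an open set $U\subseteq\PF$ is
$$C(U):=\{r_F(t)\colon F\in U,\ t>0\}.$$
The set $C(U)\cup U$ is open in $\overline\T$.
\end{definition}

\begin{definition}
Let $\UE$ be the set of those $\xi\in\PF$ such that $i(\xi,F)>0$ for all $F\in\PF\setminus\{\xi\}$. These are the foliations which are filling and uniquely ergodic. A ray is \textit{generic} if its foliation belongs to $\UE$ and it visits $K$ at arbitrarily large times. A quadratic differential $q$ of norm one is \textit{typical} if the ray of $e^{i\theta}q$ is generic for almost every $\theta$.
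\end{definition}

The rays of the differentials $e^{i\theta}q$ are the radii of the Teichm\"uller disc $\tau_q\colon\D\to\T$ centered at the base point of $q$.

\begin{theorem}[Masur \cite{Ma82}, Veech \cite{Ve}]\label{ergodic}
Typical differentials are dense in the bundle of quadratic differentials of norm one. In particular $\UE$ is dense in $\PF$.
\end{theorem}

To obtain this formulation, recall that the Masur--Veech measure has full support and is invariant under rotations. Modulo $\Mod(S)$ it is finite and ergodic for the geodesic flow, and almost every differential has its vertical foliation in $\UE$. So almost every ray is generic, and by Fubini's theorem almost every differential is typical.

Finally, the \textit{curve graph} $\mathscr C$ has as vertices the isotopy classes of essential simple closed curves of $S$, and an edge joins two classes which can be realized disjointly. Every curve defines a point of $\PF\setminus\UE$.

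\begin{theorem}[Masur--Minsky \cite{MM}, Klarreich \cite{Kl}; see also \cite{Ha}]\label{klarreich}
The graph $\mathscr C$ is connected and Gromov hyperbolic. For every $\xi\in\UE$ there is a point $[\xi]$ in its Gromov boundary such that a sequence of curves converges to $[\xi]$ if and only if it converges to $\xi$ in $\PF$.
\end{theorem}

\section{Horofunctions and the Gromov boundary}\label{sec:horo}

This section collects the facts about the geometry at infinity that we need. They are consequences of the results recalled above, and we include their short proofs.

\begin{lemma}\label{centers}
Let $\xi\in\UE$. Let $(y_j)$ be a sequence in $\T$ with $d(o,y_j)\to+\infty$, and let $(G_j)$ be a sequence in $\PF$ such that $h_{G_j}(y_j)$ is bounded from above. Then $y_j\to\xi$ if and only if $G_j\to\xi$.
\end{lemma}
\begin{proof}
Write $y_j=r_{F_j}(t_j)$. By \eqref{minsky} and \eqref{ray},
$$\log i(F_j,G_j)\leq -t_j+h_{G_j}(y_j)\longrightarrow-\infty.$$
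Hence $i(F,G)=0$ for every limit point $(F,G)$ of $(F_j,G_j)$. Since $\xi\in\UE$, we have $F=\xi$ if and only if $G=\xi$.
\end{proof}

\begin{proposition}\label{boundary}
Let $\xi\in\UE$.
\begin{enumerate}
\item If $y_j\to\xi$ and $d(y_j,z_j)$ is bounded, then $z_j\to\xi$. Consequently, if $y_j\to\xi$ and $U\subseteq\PF$ is an open set containing $\xi$, then $d(y_j,\T\setminus C(U))\to+\infty$.
\item Every ray with foliation $\xi$ converges to $\xi$.
\item Let $\alpha$ be a curve and let $(\gamma_j)$ be a sequence in $\Mod(S)$. Then $\gamma_jo\to\xi$ if and only if $\gamma_j\alpha\to[\xi]$.
\end{enumerate}
\end{proposition}
\begin{proof}
For (1), write $y_j=r_{F_j}(t_j)$ and apply Lemma \ref{centers} to $(z_j)$ with $G_j=F_j$. For (2), apply it with $G_j=\xi$.

Each of the two conditions in (3) implies that $(\gamma_j)$ leaves every finite set, so that $d(o,\gamma_jo)\to+\infty$. Let $G_j\in\PF$ be the class of $\gamma_j\alpha$. Then
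$$h_{G_j}(\gamma_jo)=\frac12\log\frac{\Ext_o(\alpha)}{\Ext_o(\gamma_j\alpha)}.$$
This is bounded from above, because the extremal lengths of the curves on the surface $o$ have a positive lower bound. Now apply Lemma \ref{centers} and Theorem \ref{klarreich}.
\end{proof}

\begin{remark}
For $\xi\in\UE$ the function $h_\xi$ is the Busemann function of the rays with foliation $\xi$ \cite{Wa}, and for almost every $\xi$ these rays approach each other \cite{Ma80}. Proposition \ref{boundary} thus plays the role that the comparison between the horofunction and Gromov compactifications has in \cite{AFGG}. We will not use these two facts.
\end{remark}

\begin{lemma}\label{cone}
Let $(w^1_j),\dots,(w^m_j)$ be sequences in $\T$ converging to points $F^1,\dots,F^m$ of $\PF$, and let $\xi\in\UE\setminus\{F^1,\dots,F^m\}$. Then $\xi$ has an open neighborhood $U\subseteq\PF$ such that
$$\lim_{j\to\infty}\ \inf_{y\in C(U)}\big(d(y,w^l_j)-d(y,o)\big)=+\infty,\qquad l=1,\dots,m.$$
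\end{lemma}
\begin{proof}
Let $F^l_j$ be the foliation of the ray from $o$ through $w_j^l$. Since $F^l_j\to F^l$ and $i(\xi,F^l)>0$, there are $c>0$ and an open neighborhood $U$ of $\xi$ such that $i(F,F^l_j)\geq c$ for all $F\in U$, all $l$ and all large $j$. Let $y=r_F(t)$ with $F\in U$. By \eqref{minsky} and \eqref{ray},
$$d(y,w^l_j)\geq h_F(w^l_j)-h_F(y)\geq \log c+d(o,w^l_j)+d(o,y),$$
and $d(o,w^l_j)\to+\infty$.
\end{proof}

\begin{proposition}\label{chains}
There is $R_0>0$ with the following property. Let $\xi\in\UE$, and let $W\subseteq\T$ contain all the points of $\T$ which are sufficiently close to $\xi$. Then $\xi$ has an open neighborhood $W'\subseteq\overline\T$ such that any two points of $\Gamma o\cap W'$ are the endpoints of a finite sequence in $\Gamma o\cap W$ whose consecutive terms are at distance at most $R_0$.
\end{proposition}
\begin{proof}
The group $\Mod(S)$ has finitely many orbits of vertices and of edges in $\mathscr C$, and the stabilizer of a curve is finitely generated. Let $\alpha=\alpha_1,\alpha_2,\dots,\alpha_p$ represent the orbits of vertices. There is a finite set $E\subseteq\Mod(S)$ such that, whenever $\varphi\alpha_a$ and $\psi\alpha_b$ are equal or adjacent,
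\begin{equation}\label{doublecoset}
\varphi^{-1}\psi\in\Stab(\alpha_a)\,E\,\Stab(\alpha_b).
\end{equation}
Let $A$ be a finite symmetric set containing $E$ and generators of every $\Stab(\alpha_a)$, and let $R_0:=1+\max_{s\in A}d(o,so)$.

Let $\gamma,\gamma'\in\Mod(S)$, and choose a geodesic of $\mathscr C$ from $\gamma\alpha$ to $\gamma'\alpha$. Write its vertices as $\varphi_i\alpha_{a_i}$, where the first $\varphi_i$ is $\gamma$ and the last is $\gamma'$ (if $\gamma\alpha=\gamma'\alpha$, list this vertex twice). Expand each $\varphi_i^{-1}\varphi_{i+1}$ as a word in $A$ according to \eqref{doublecoset}. We obtain a sequence $\gamma=\psi_0,\dots,\psi_M=\gamma'$ with $\psi_l^{-1}\psi_{l+1}\in A$, in which every $\psi_l$ sends some $\alpha_a$ to a vertex of the geodesic. Therefore $d(\psi_lo,\psi_{l+1}o)\leq R_0$, and $\psi_l\alpha$ is within distance $\max_a d_{\mathscr C}(\alpha,\alpha_a)$ of the geodesic.

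Suppose that no neighborhood $W'$ has the required property. Then there are $\gamma_j,\gamma_j'$ with $\gamma_jo\to\xi$ and $\gamma_j'o\to\xi$, and terms $\psi^j$ of the corresponding sequences, such that $\psi^jo\notin W$. By Proposition \ref{boundary}(3), both $\gamma_j\alpha$ and $\gamma'_j\alpha$ converge to $[\xi]$. In a Gromov hyperbolic graph, points at bounded distance from the geodesics joining two such sequences also converge to $[\xi]$. Hence $\psi^j\alpha\to[\xi]$, and so $\psi^jo\to\xi$. This contradicts $\psi^jo\notin W$.
\end{proof}

\section{Proper holomorphic correspondences}\label{sec:corr}

\begin{definition}
Let $D,D'\subseteq\C^N$ be bounded domains. A \textit{proper holomorphic correspondence} is a nonempty closed analytic set $V\subseteq D\times D'$ of pure dimension $N$ such that the projections $V\to D$ and $V\to D'$ are proper.
\end{definition}

Compact analytic subsets of $\C^N$ are finite, so the two projections are finite branched coverings \cite{Ch}. Let $k$ and $k'$ be their degrees, and set
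$$\kappa:=\log\max\{k,k'\}.$$
For $x\in D$ let $V(x)$ be the unordered $k$-tuple of the points $x'$ with $(x,x')\in V$, counted with multiplicity. It depends continuously on $x$. Outside a nowhere dense analytic set $Z\subseteq D$ it is locally given by $k$ holomorphic maps with distinct values. It follows that a continuous function of $x$ which is holomorphic, or plurisubharmonic, outside $Z$ has the same property on all of $D$. We define the $k'$-tuple $V^{-1}(x')$ in the same way.

In the rest of this section $D$ and $D'$ are admissible. The next result is a Schwarz lemma for correspondences. For other results of this kind see \cite{NR,Ver}. What matters here is that the error is additive and that the fibers are matched bijectively.

\begin{proposition}\label{schwarz}
Let $x,y\in D$. One can order the tuples $V(x)=(x_1,\dots,x_k)$ and $V(y)=(y_1,\dots,y_k)$ so that
$$d_{D'}(x_i,y_i)\leq d_D(x,y)+\log k,\qquad i=1,\dots,k.$$
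\end{proposition}
\begin{proof}
By continuity we may assume that $x,y$ are distinct and do not lie in $Z$. Let $\varphi\colon\D\to D$ be a complex geodesic with $\varphi(0)=x$ and $\varphi(r)=y$, where $r=\tanh d_D(x,y)$. Over the complement of the discrete set $\varphi^{-1}(Z)$, the pull-back of $V$ by $\varphi$ is a $k$-sheeted covering. Filling in the punctures we obtain a Riemann surface $X$, possibly disconnected, a proper holomorphic map $\pi\colon X\to\D$ of degree $k$, and a holomorphic map $s\colon X\to D'$. The map $\pi$ is unramified at the points $p_1,\dots,p_k$ over $0$ and at the points $q_1,\dots,q_k$ over $r$, and
$$V(x)=(s(p_1),\dots,s(p_k)),\qquad V(y)=(s(q_1),\dots,s(q_k)).$$

Let $G_\D$ and $G_X$ be the positive Green functions of $\D$ and $X$, where $G_X=0$ for points in different components. By minimality of the Green function, $0\leq G_X(\cdot,q_l)\leq G_\D(\pi(\cdot),r)$. Since $\pi$ is proper, these functions tend to $0$ at infinity in $X$. The difference between the two sides of
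$$\sum_{l=1}^kG_X(p,q_l)=G_\D(\pi(p),r)$$
is harmonic in $p$ and tends to $0$ at infinity, so this identity holds. In the same way $\sum_iG_X(p_i,q)=G_\D(0,\pi(q))$. Therefore the matrix
$$M_{il}:=\frac{G_X(p_i,q_l)}{\log(1/r)}$$
is doubly stochastic.

Consider $a$ rows of $M$, and let $b$ be the number of columns in which at least one of these rows has an entry $\geq k^{-2}$. Summing the entries of the $a$ rows gives $a<b+1$, that is $a\leq b$. By Hall's marriage theorem we can reorder the points $q_l$ so that $M_{ii}\geq k^{-2}$ for all $i$. Set $x_i:=s(p_i)$ and $y_i:=s(q_i)$.

By Definition \ref{admissible}(3), on the component of $X$ containing $p_i$ and $q_i$ the negative function $v:=\log\tanh d_{D'}(s(\cdot),y_i)$ is subharmonic or identically $-\infty$. In a local coordinate $t$ centered at $q_i$ we have $v\leq\log|t|+O(1)$. The maximum principle gives $v\leq-G_X(\cdot,q_i)$, and evaluating at $p_i$ we obtain
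$$\tanh d_{D'}(x_i,y_i)\leq r^{1/k^2}.$$
Write $r=e^{-2u}$. Since $\tanh$ is concave on $[0,+\infty)$,
$$e^{2d_{D'}(x_i,y_i)}\leq\coth(u/k^2)\leq k^2\coth u=k^2e^{2d_D(x,y)}.\qedhere$$
\end{proof}

We say that $y_i$ is \textit{matched} with $x_i$. Of course the proposition applies to $V^{-1}$ as well.

\begin{definition}
Let $L>0$. A point $(x,x')\in V$ is \textit{$L$-isolated} if
\begin{enumerate}
\item $x'$ occurs once in $V(x)$, and the other $k-1$ points of $V(x)$ are at distance greater than $L$ from $x'$,
\item $x$ occurs once in $V^{-1}(x')$, and the other $k'-1$ points of $V^{-1}(x')$ are at distance greater than $L$ from $x$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{branch}
Let $R>0$ and let $(x,x')\in V$ be $(2R+4\kappa)$-isolated.
\begin{enumerate}
\item For $y\in B(x,R+\kappa)$ the tuple $V(y)$ has exactly one point $f(y)$ in $B(x',R+2\kappa)$. The map $f$ is holomorphic, $f(x)=x'$, and $d(x',f(y))\leq d(x,y)+\kappa$.
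\item Let $f^-\colon B(x',R+\kappa)\to D$ be obtained in the same way from $V^{-1}$. Then $f^-\circ f={\rm id}$ on $B(x,R)$ and $f\circ f^-={\rm id}$ on $B(x',R)$.
\item For all $\rho,\varepsilon>0$, if $R$ is large enough in terms of $\rho,\varepsilon,\kappa$, then $f$ changes distances in $B(x,\rho)$ by at most $\varepsilon$, and $f^-$ changes distances in $B(x',\rho)$ by at most $\varepsilon$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Match $V(y)$ with $V(x)$. The point matched with $x'$ is at distance at most $d(x,y)+\kappa<R+2\kappa$ from $x'$. The others are at distance greater than $(2R+4\kappa)-(R+2\kappa)=R+2\kappa$ from $x'$. Hence $f$ is well defined and continuous. It is holomorphic outside $Z$, and thus everywhere.

(2) If $y\in B(x,R)$, then $f(y)\in B(x',R+\kappa)$, and $y$ is a point of $V^{-1}(f(y))$ lying in $B(x,R+2\kappa)$. So $f^-(f(y))=y$. The other identity is symmetric.

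(3) Let $y,z\in B(x,\rho)$ and $R>3\rho$. A complex geodesic through $z$ and centered at $y$ maps the disc of radius $\tanh(R-\rho)$ into $B(x,R)$. Composing it with $f$ gives
$$\tanh d(f(y),f(z))\leq\frac{\tanh d(y,z)}{\tanh(R-\rho)}.$$
The same estimate holds for $f^-$. The lower bounds follow from (2), by applying these estimates with $\rho+\kappa$ in place of $\rho$.
\end{proof}

We call $f$ the \textit{branch of $V$ through $(x,x')$}.

\section{Rescaling}\label{sec:rescaling}

We first show that there are very isolated points over the set $K$, where it is possible to rescale by automorphisms.

\begin{proposition}\label{isolated}
Let $D'\subseteq\C^N$ be admissible and let $V\subseteq\T\times D'$ be a proper holomorphic correspondence. For every $L>0$ there is an $L$-isolated point $(x,x')\in V$ with $x\in K$.
\end{proposition}
\begin{proof}
For a linear form $\lambda$ on $\C^N$ and $V(x)=(x_1,\dots,x_k)$, set
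$$P(x):=\prod_{i\neq l}\lambda(x_i-x_l),$$
where an empty product equals $1$. Define $P'$ on $D'$ in the same way using $V^{-1}$. These are bounded holomorphic functions, and we choose $\lambda$ so that neither vanishes identically. The projections of $V$ are finite, so the zero set of $P(x)P'(x')$ in $V$ has dimension less than $N$. Hence $m:=\sup_V|P(x)P'(x')|$ is positive.

Choose $\varepsilon>0$ such that $\varepsilon(|x|^2+|x'|^2)\leq m/2$ on $\T\times D'$, and set
$$u(x,x'):=|P(x)P'(x')|+\varepsilon|x|^2+\varepsilon|x'|^2,\qquad M:=\sup_Vu\geq m,$$
$$u_1(x):=\max_{x'\in V(x)}u(x,x'),\qquad u_2(x'):=\max_{x\in V^{-1}(x')}u(x,x').$$
Each of $u_1,u_2$ is the sum of $\varepsilon|\cdot|^2$ and of a bounded continuous plurisubharmonic function, and has supremum $M$.

We claim that $\sup_Ku_1=M$. Let $q$ be a typical differential. By Littlewood's theorem the bounded subharmonic function $u_1\circ\tau_q$ has radial limits almost everywhere, and its value at $0$ is at most their average. Almost every radius visits $K$ at arbitrarily large times, so $u_1(\tau_q(0))\leq\sup_Ku_1$. The points $\tau_q(0)$ are dense in $\T$ by Theorem \ref{ergodic}, and the claim follows.

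Choose $(x_j,x_j')\in V$ with $x_j\in K$ and $u(x_j,x_j')\to M$. Then $|P(x_j)P'(x_j')|\geq m/3$ for large $j$. All the factors of $P$ and $P'$ are bounded. So there is $c>0$ such that, for large $j$, any two entries of $V(x_j)$ are at Euclidean distance at least $c$, and the same holds for $V^{-1}(x_j')$.

It remains to show that the Euclidean diameters of $B(x_j,L+1)$ and $B(x_j',L+1)$ tend to $0$. Let $\varphi(\zeta)=x_j'+\sum_{\nu\geq1}a_\nu\zeta^\nu$ be a holomorphic map from $\D$ to $D'$. Averaging $u_2\circ\varphi$ over circles of radius tending to $1$, we get
$$M\geq u_2(x_j')+\varepsilon\sum_{\nu\geq1}|a_\nu|^2.$$
By the Cauchy--Schwarz inequality,
$$|\varphi(\zeta)-x_j'|^2\leq\frac{M-u(x_j,x_j')}{\varepsilon(1-|\zeta|^2)}.$$
Every point of $B(x_j',L+1)$ has the form $\varphi(\zeta)$ with $|\zeta|<\tanh(L+1)$, so the diameter of this ball tends to $0$. The same argument with $u_1$ applies to $B(x_j,L+1)$.
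\end{proof}

\begin{theorem}\label{convex}
If $D'\subseteq\C^N$ is a bounded convex domain, there is no proper holomorphic correspondence $V\subseteq\T\times D'$.
\end{theorem}
\begin{proof}
Suppose that $V$ exists. Take $j$-isolated points $(x_j,x_j')$ with $x_j\in\gamma_jB(o,1)$ and $\gamma_j\in\Gamma$, let $f_j$ be the branches through them, and set $g_j:=f_j\circ\gamma_j$. The maps $g_j$ are defined on open sets exhausting $\T$. Fix $y,z\in\T$. By Lemma \ref{branch}(3), $d_{D'}(g_j(y),g_j(z))\to d(y,z)$. By Lempert's theorem there are holomorphic functions $\chi_j\colon D'\to\D$ with
$$\chi_j(g_j(y))=0,\qquad \chi_j(g_j(z))=\tanh d_{D'}(g_j(y),g_j(z)).$$
A subsequence of $(\chi_j\circ g_j)$ converges to a holomorphic function $\chi\colon\T\to\D$ with $\chi(y)=0$ and $\chi(z)=\tanh d(y,z)$. So the Carath\'eodory and Teichm\"uller distances of $\T$ coincide. But they are different whenever $N\geq 2$, by a theorem of Markovic \cite{Mar} for closed surfaces and of Gekhtman--Markovic \cite{GM} in general.
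\end{proof}

When both domains are Teichm\"uller spaces, the rescaled branches converge to a biholomorphism.

\begin{proposition}\label{rescaling}
Let $V\subseteq\T\times\T'$ be a proper holomorphic correspondence between Teichm\"uller spaces of dimension $N\geq2$. For all $R,\varepsilon>0$ there is $L(R,\varepsilon)\geq2R+4\kappa$ with the following property. If $(x,x')\in V$ is $L(R,\varepsilon)$-isolated and $x\in K$, then there is a biholomorphism $\Phi\colon\T\to\T'$ such that the branch $f$ through $(x,x')$ satisfies
$$d(f(z),\Phi(z))<\varepsilon,\qquad z\in B(x,R).$$
\end{proposition}
\begin{proof}
Otherwise the conclusion fails for a sequence of $j$-isolated points $(x_j,x_j')$ with $x_j\in K$. Let $f_j,f_j^-$ be given by Lemma \ref{branch}. The conclusion is not affected by composing $f_j$ with automorphisms of $\T$ and of $\T'$. After passing to a subsequence, we may therefore assume that $x_j\to x_\infty\in\T$.

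We claim that $(x'_j)$ projects to a relatively compact subset of the moduli space. If not, by Mumford's compactness theorem we may assume that the surface $x_j'$ contains an essential annulus whose modulus tends to infinity. The Dehn twist $t_j\in\Aut(\T')$ in this annulus is represented by a quasiconformal map with dilatation tending to $1$, so $d(x_j',t_jx_j')\to0$. On the other hand, the orbit of $x_j'$ under the powers of $t_j$ is unbounded. Hence, given any $a>0$, there are powers $s_j$ of $t_j$ with $d(x_j',s_jx_j')\to a$. Consider
$$\sigma_j:=f_j^-\circ s_j\circ f_j,\qquad \sigma_j^-:=f_j^-\circ s_j^{-1}\circ f_j.$$
By Lemma \ref{branch}, on any fixed ball of $\T$ these maps are defined for large $j$, take values in a fixed compact subset of $\T$, and are inverse to each other. By Montel's theorem a subsequence of $(\sigma_j)$ converges to some $\sigma\in\Gamma$. Lemma \ref{branch}(3) gives
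$$d(x_\infty,\sigma(x_\infty))=\lim_{j\to\infty} d\big(f_j^-(x_j'),f_j^-(s_jx_j')\big)=a.$$
Since $a>0$ is arbitrary and $\Gamma$ is countable, this is impossible. The claim is proved.

We may thus assume that $(x_j')$ converges in $\T'$. By Lemma \ref{branch} and Montel's theorem, along a subsequence $f_j$ and $f_j^-$ converge locally uniformly to holomorphic maps $\Phi\colon\T\to\T'$ and $\Phi^-\colon\T'\to\T$ which are inverse to each other. Then the conclusion holds for some large $j$, a contradiction.
\end{proof}

\begin{remark}\label{invariance}
The set $K$ is $\Gamma$-invariant. So the same constants $L(R,\varepsilon)$ work for the image of $V$ under any map $\gamma\times\Psi$, where $\gamma\in\Gamma$ and $\Psi\colon\T'\to\T$ is a biholomorphism.
\end{remark}

\section{Approaching branches}\label{sec:approach}

In this section we prove Theorem \ref{intro2}. Let $V\subseteq\T\times\T'$ be an irreducible proper holomorphic correspondence.

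By Propositions \ref{isolated} and \ref{rescaling}, for every $j\geq1$ we can find a $j$-isolated point of $V$ lying over $\gamma_jB(o,1)$ for some $\gamma_j\in\Gamma$, whose branch is within distance $1/j$ of a biholomorphism $\Phi_j\colon\T\to\T'$ on the ball of radius $j$. Set
$$V_j:=\big(\gamma_j^{-1}\times\gamma_j^{-1}\Phi_j^{-1}\big)(V)\subseteq\T\times\T.$$
Then $V_j$ has a $j$-isolated point $(x_j,x_j')$ with
\begin{equation}\label{normalization}
d(o,x_j)\leq2,\qquad d(o,x_j')\leq2,
\end{equation}
and the branches $f_j$ through these points converge to the identity locally uniformly. It suffices to show that $V_j$ is the diagonal for some $j$.

Let $w^1_j,\dots,w^m_j$, with $m=k+k'-2$, be the entries of $V_j(x_j)$ other than $x_j'$ together with the entries of $V_j^{-1}(x_j')$ other than $x_j$. Their distance from $o$ tends to infinity, so along a subsequence each $(w^l_j)$ converges to a point of $\PF$. Choose $\xi\in\UE$ different from these $m$ points. By Lemma \ref{cone} there is an open neighborhood $U\subseteq\PF$ of $\xi$ such that, for all large $j$, the cone $C:=C(U)$ satisfies
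\begin{equation}\label{far}
d(y,w^l_j)>d(y,o)+2\kappa+6,\qquad y\in C,\quad l=1,\dots,m.
\end{equation}
From now on we consider only such $j$. The cone $C$ does not depend on $j$.

We need two lemmas. The first says that $V_j$ has at most one branch from the cone to itself.

\begin{lemma}\label{onebranch}
Let $(y,y')\in V_j\cap(C\times C)$. Then $y'$ is the only entry of $V_j(y)$ in $C$, and $y$ is the only entry of $V_j^{-1}(y')$ in $C$, counting multiplicities. In particular, if $(y,y')\in V_j$ satisfies
$$d(y,y')\leq1,\qquad d(y,\T\setminus C)>L+1,$$
then it is $L$-isolated.
\end{lemma}
\begin{proof}
Using Proposition \ref{schwarz}, fix a matching of $V_j(y)$ with $V_j(x_j)$. Let $z\in C$ be any entry of $V_j(y)$, and set $t:=d(o,y)$ and $t':=d(o,z)$. If $z$ is matched with $x_j'$, then by \eqref{normalization}
\begin{equation}\label{first}
t'\leq t+\kappa+4.
\end{equation}
If $z$ is matched with some $w^l_j$, then by \eqref{far}
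\begin{equation}\label{second}
t'+2\kappa+6<d(z,w^l_j)\leq t+\kappa+2.
\end{equation}
So \eqref{first} holds in both cases.

Now $y\in C$ is an entry of $V_j^{-1}(z)$. Matching this tuple with $V_j^{-1}(x_j')$, the same argument gives $t\leq t'+\kappa+4$. This is incompatible with \eqref{second}. Hence every entry of $V_j(y)$ in $C$ is matched with $x_j'$, and there is only one such entry. The statement about $V_j^{-1}(y')$ is symmetric.

Under the assumptions of the last assertion, $y$ and $y'$ belong to $C$ and are at distance greater than $L$ from $\T\setminus C$, which contains all the other entries.
\end{proof}

Let $\eta$ be as in Remark \ref{discrete}, let $R_0$ be as in Proposition \ref{chains}, and set $R:=R_0+4$.

\begin{definition}
A point $y\in\Gamma o$ is \textit{good} for $V_j$ if for every $z\in B(y,1)$ there is $z'\in V_j(z)$ with $d(z,z')<\eta$.
\end{definition}

The second lemma says that, deep inside the cone, a branch which is close to the identity is in fact much closer, and on a larger ball.

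\begin{lemma}\label{improve}
Let $y$ be good for $V_j$, let $x\in B(y,1)$, and let $0<\varepsilon\leq\eta$. If
$$d(x,\T\setminus C)>L(R,\varepsilon)+1,$$
then for every $z\in B(x,R)$ there is $z'\in V_j(z)$ with $d(z,z')<\varepsilon$.
\end{lemma}
\begin{proof}
Choose $x'\in V_j(x)$ with $d(x,x')<\eta$. We have $x\in K$, and by Lemma \ref{onebranch} the point $(x,x')$ is $L(R,\varepsilon)$-isolated. By Proposition \ref{rescaling} and Remark \ref{invariance}, there is $\Phi\in\Gamma$ such that the branch $f$ through $(x,x')$ satisfies $d(f(z),\Phi(z))<\varepsilon$ on $B(x,R)$.

Let $z\in B(y,1)\subseteq B(x,2)$, and choose $z'\in V_j(z)$ with $d(z,z')<\eta$. Then $d(z',x')<2+2\eta<R$, so $z'=f(z)$ by Lemma \ref{branch}(1). Hence $d(z,\Phi(z))<2\eta$ on $B(y,1)$, and $\Phi={\rm id}$ by Remark \ref{discrete}. It follows that $d(z,f(z))<\varepsilon$ on $B(x,R)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro2}]
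Set
$$W:=\{y\in\T\colon d(y,\T\setminus C)>L(R,\eta)+1\}.$$
By Proposition \ref{boundary}(1), $W$ contains all the points of $\T$ sufficiently close to $\xi$. Let $W'$ be the open neighborhood of $\xi$ given by Proposition \ref{chains}, and set $U':=U\cap W'$, a nonempty open subset of $\PF$. None of these sets depends on $j$.

Let $r$ be a generic ray with foliation $\zeta\in U'$. Such rays exist by Theorem \ref{ergodic}. There are times $t_\nu\to+\infty$ and points $y_\nu\in\Gamma o$ such that $z_\nu:=r(t_\nu)\in B(y_\nu,1)$. By Proposition \ref{boundary} both $(z_\nu)$ and $(y_\nu)$ converge to $\zeta$, and therefore
\begin{equation}\label{returns}
y_\nu\in\Gamma o\cap W'\ \text{ for large }\nu,\qquad d(z_\nu,\T\setminus C)\to+\infty.
\end{equation}
In particular there exists a point $y_*\in\Gamma o\cap W'$. Since $f_j\to{\rm id}$, this point is good for $V_j$ when $j$ is large. We fix such a $j$ for the rest of the proof.

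Lemma \ref{improve}, with $x=y$ and $\varepsilon=\eta$, shows that if $y\in\Gamma o\cap W$ is good, then so is every point of $\Gamma o$ at distance at most $R_0$ from $y$. Starting from $y_*$ and following the finite sequences given by Proposition \ref{chains}, we find that every point of $\Gamma o\cap W'$ is good.

Now let $r$ be any generic ray with foliation in $U'$, and let $z_\nu,y_\nu$ be as above. By \eqref{returns}, for every $0<\varepsilon\leq\eta$ we can apply Lemma \ref{improve} with $y=y_\nu$ and $x=z_\nu$ as soon as $\nu$ is large. So there are $z_\nu'\in V_j(z_\nu)$ with $d(z_\nu,z_\nu')\to0$. Since $\T$ is a bounded domain, this implies
\begin{equation}\label{approach}
|z_\nu-z_\nu'|\longrightarrow0.
\end{equation}

For a linear form $\lambda$ on $\C^N$ consider the bounded holomorphic function
$$Q_\lambda(z):=\prod_{z'\in V_j(z)}\lambda(z'-z),\qquad z\in\T.$$
By \eqref{approach}, $\liminf_{t\to+\infty}|Q_\lambda(r(t))|=0$ for every generic ray $r$ with foliation in $U'$.

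Let $q$ be a typical differential with vertical foliation in $U'$. The radii of $\tau_q$ ending in some open arc of $\partial\D$ have their foliations in $U'$, and almost all of them are generic. By Fatou's theorem $Q_\lambda\circ\tau_q$ has radial limits almost everywhere, and these vanish almost everywhere on the arc. By the theorem of F.\ and M.\ Riesz, $Q_\lambda\circ\tau_q\equiv0$.

The differentials with vertical foliation in $U'$ form an open set which projects onto $\T$. By Theorem \ref{ergodic}, the centers $\tau_q(0)$ of the discs just considered are therefore dense in $\T$. Hence $Q_\lambda\equiv0$ for every $\lambda$. If some $z\in\T$ did not belong to $V_j(z)$, we could choose $\lambda$ with $Q_\lambda(z)\neq0$. So $V_j$ contains the diagonal. As $V_j$ is irreducible of dimension $N$, it equals the diagonal, and $V$ is the graph of $\Phi_j$.
\end{proof}

\section{Proper images of Teichm\"uller spaces}\label{sec:images}

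We now apply Theorem \ref{intro2} to the equivalence relation defined by a proper map. This gives the counterpart of Rudin's theorem \cite{Ru}.

\begin{theorem}\label{quotient}
Let $Y$ be a connected normal complex space of dimension $N$ and let $f\colon\T\to Y$ be a proper holomorphic map. Then the group
$$G:=\{\gamma\in\Gamma\colon f\circ\gamma=f\}$$
is finite, and $f$ induces a biholomorphism $\T/G\to Y$.
\end{theorem}
\begin{proof}
The fibers of $f$ are compact analytic subsets of a bounded domain, so they are finite. Since $Y$ is connected, normal and of dimension $N$, the finite map $f$ is surjective and open. Hence both projections of the analytic set
$$V:=\{(x,x')\in\T\times\T\colon f(x)=f(x')\}$$
are proper, finite and open. Thus $V$ has pure dimension $N$ and is a proper holomorphic correspondence. It has finitely many irreducible components, and by Theorem \ref{intro2} they are graphs of automorphisms. These automorphisms are exactly the elements of $G$. So $G$ is finite and the fibers of $f$ are its orbits. The induced map $\T/G\to Y$ is a holomorphic bijection between normal spaces, and therefore a biholomorphism.
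\end{proof}

\begin{corollary}\label{nobranching}
Let $g\geq4$. Every proper holomorphic map $f$ from $\T_{g,0}$ to a connected complex manifold of dimension $3g-3$ is a biholomorphism.
\end{corollary}
\begin{proof}
Let $G$ be as in Theorem \ref{quotient}. For $g\geq 3$ the group $\Mod(S)$ acts faithfully, so we may regard $G$ as a subgroup of it. If an element of prime order $p$ has fixed points in $\T_{g,0}$, they form the Teichm\"uller space of a quotient surface of genus $h$ with $b$ marked points, where
$$2g-2=p(2h-2)+b(p-1).$$
Its dimension $3h-3+b$ equals $2g-1-h$ if $p=2$, and is at most $g-1$ if $p\geq3$. Hence the points with nontrivial stabilizer in $G$ form an analytic set of codimension at least $g-2\geq2$.

Outside this set $f$ is locally injective. The critical set of $f$ is empty or a hypersurface, so it must be empty. Therefore $G$ acts freely. A nontrivial finite group cannot act freely on a contractible manifold, so $G$ is trivial.
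\end{proof}

\begin{remark}
The bound on the genus is sharp. A hyperelliptic involution fixes a hypersurface in $\T_{3,0}$, and a bielliptic involution fixes a hypersurface in $\T_{2,0}$. In both cases the quotient is a complex manifold and the quotient map is proper of degree two.
\end{remark}

Our method leaves two related questions open. By Proposition \ref{schwarz}, for a proper map $f$ between admissible domains of the same dimension the function
$$x\longmapsto d(o,x)-d(f(o),f(x))$$
is bounded. In the terminology of \cite{AFGG}, such a map has bounded dilation at the boundary. Let $\T$ have dimension at least two.
\begin{enumerate}
\item Let $f$ be a holomorphic self-map of $\T$ for which this function is bounded on each ray in a set of positive measure of rays starting at $o$. Must $f$ be an automorphism?
\item Let $f\colon\T\to\T'$ be a holomorphic map with bounded dilation, where $\dim\T'>\dim\T$. Must $f$ be an isometric embedding?
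\end{enumerate}

\begin{thebibliography}{99}

\bibitem{Al} H. Alexander, \textit{Proper holomorphic mappings in $\C^n$}, Indiana Univ. Math. J. \textbf{26} (1977).

\bibitem{AAS} S. Antonakoudis, J. Aramayona, J. Souto, \textit{Holomorphic maps between moduli spaces}, Ann. Inst. Fourier \textbf{68} (2018).

\bibitem{AFGG} L. Arosio, M. Fiacchi, S. Gontard, L. Guerini, \textit{The horofunction boundary of a Gromov hyperbolic space}, Math. Ann. \textbf{388} (2024).

\bibitem{BB} E. Bedford, S. Bell, \textit{Boundary behavior of proper holomorphic correspondences}, Math. Ann. \textbf{272} (1985).

\bibitem{BS} F. Benirschke, C. Serv\'an, \textit{Isometric embeddings of Teichm\"uller spaces are covering constructions}, Adv. Math. (2024).

\bibitem{Bo} B. H. Bowditch, \textit{Large-scale rank and rigidity of the Teichm\"uller metric}, J. Topol. \textbf{9} (2016).

\bibitem{Ch} E. M. Chirka, \textit{Complex analytic sets}, Kluwer, 1989.

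\bibitem{EK} C. J. Earle, I. Kra, \textit{On holomorphic mappings between Teichm\"uller spaces}, in: Contributions to analysis, Academic Press, 1974.

\bibitem{EMR} A. Eskin, H. Masur, K. Rafi, \textit{Rigidity of Teichm\"uller space}, Geom. Topol. \textbf{22} (2018).

\bibitem{FM} B. Farb, D. Margalit, \textit{A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem{GM} D. Gekhtman, V. Markovic, \textit{Classifying complex geodesics for the Carath\'eodory metric on low-dimensional Teichm\"uller spaces}, J. Anal. Math. \textbf{140} (2020).

\bibitem{Ha} U. Hamenst\"adt, \textit{Train tracks and the Gromov boundary of the complex of curves}, in: Spaces of Kleinian groups, Cambridge University Press, 2006.

\bibitem{HN} G. M. Henkin, R. Novikov, \textit{Proper mappings of classical domains}, in: Linear and complex analysis problem book, Lecture Notes in Math. 1043, Springer, 1984.

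\bibitem{HM} J. Hubbard, H. Masur, \textit{Quadratic differentials and foliations}, Acta Math. \textbf{142} (1979).

\bibitem{IS} Y. Imayoshi, H. Shiga, \textit{A finiteness theorem for holomorphic families of Riemann surfaces}, in: Holomorphic functions and moduli II, Springer, 1988.

\bibitem{JP} M. Jarnicki, P. Pflug, \textit{Invariant distances and metrics in complex analysis}, second edition, de Gruyter, 2013.

\bibitem{Ke} S. P. Kerckhoff, \textit{The asymptotic geometry of Teichm\"uller space}, Topology \textbf{19} (1980).

\bibitem{Kl} E. Klarreich, \textit{The boundary at infinity of the curve complex and the relative Teichm\"uller space}, arXiv:1803.10339.

\bibitem{Kr} S. L. Krushkal, \textit{The Green function of Teichm\"uller spaces with applications}, Bull. Amer. Math. Soc. \textbf{27} (1992).

\bibitem{Le} L. Lempert, \textit{La m\'etrique de Kobayashi et la repr\'esentation des domaines sur la boule}, Bull. Soc. Math. France \textbf{109} (1981).

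\bibitem{Mar} V. Markovic, \textit{Carath\'eodory's metrics on Teichm\"uller spaces and $L$-shaped pillowcases}, Duke Math. J. \textbf{167} (2018).

\bibitem{Ma80} H. Masur, \textit{Uniquely ergodic quadratic differentials}, Comment. Math. Helv. \textbf{55} (1980).

\bibitem{Ma82} H. Masur, \textit{Interval exchange transformations and measured foliations}, Ann. of Math. \textbf{115} (1982).

\bibitem{MM} H. Masur, Y. Minsky, \textit{Geometry of the complex of curves I: Hyperbolicity}, Invent. Math. \textbf{138} (1999).

\bibitem{Min} Y. Minsky, \textit{Teichm\"uller geodesics and ends of hyperbolic $3$-manifolds}, Topology \textbf{32} (1993).

\bibitem{Miy} H. Miyachi, \textit{Pluripotential theory on Teichm\"uller space I: Pluricomplex Green function}, Conform. Geom. Dyn. \textbf{23} (2019).

\bibitem{NR} A. Nokrane, T. Ransford, \textit{Schwarz's lemma for algebroid multifunctions}, Complex Variables Theory Appl. \textbf{45} (2001).

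\bibitem{Pi} S. Pinchuk, \textit{The scaling method and holomorphic mappings}, Proc. Sympos. Pure Math. \textbf{52}, Part 1, Amer. Math. Soc., 1991.

\bibitem{Ro} H. L. Royden, \textit{Automorphisms and isometries of Teichm\"uller space}, in: Advances in the theory of Riemann surfaces, Ann. of Math. Studies 66, 1971.

\bibitem{Ru} W. Rudin, \textit{Proper holomorphic maps and finite reflection groups}, Indiana Univ. Math. J. \textbf{31} (1982).

\bibitem{Ve} W. A. Veech, \textit{The Teichm\"uller geodesic flow}, Ann. of Math. \textbf{124} (1986).

\bibitem{Ver} K. Verma, \textit{A Schwarz lemma for correspondences and applications}, Publ. Mat. \textbf{47} (2003).

\bibitem{Wa} C. Walsh, \textit{The asymptotic geometry of the Teichm\"uller metric}, Geom. Dedicata \textbf{200} (2019).

\end{thebibliography}

\end{document}
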